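# A lower bound for the entropy of pseudo-Anosovs on closed surfaces and the regular ideal octahedron

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\delta_g$ be the minimal dilatation of a pseudo-Anosov on a closed surface of genus $g$, and let $v_8$ be the volume of the regular ideal octahedron. We prove that $\liminf g\log\delta_g\ge v_8/2\pi\approx0.5831$. The previous bound is $0.3208$, and the conjectured limit is $0.9624$. The main step shows that a pseudo-Anosov on a closed surface which fixes a nonzero homology class has normalized entropy at least $v_8/\pi$. The proof drills closed orbits from the mapping torus and plays the volume of the result against the Alexander polynomial.

## 1. Introduction

Let $\phi$ be a pseudo-Anosov mapping class on an orientable surface $\varSigma$ of finite type, with dilatation $\lambda(\phi)$ and mapping torus $\mathbb T(\phi)$. Its *normalized entropy* is
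$$\mathrm{Ent}(\phi)=|\chi(\varSigma)|\log\lambda(\phi).$$
We write $\delta_g$ for the least dilatation on the closed surface of genus $g$. Penner [Pe] showed that $\log\delta_g$ has order $1/g$, which led to the following question.

**Question 1.1** ([Mc]). Does $g\log\delta_g$ converge, and to what?

The known upper bound was found by Hironaka. It was obtained again, from the Whitehead sister link exterior, by Aaber–Dunfield and Kin–Takasawa.

**Theorem 1.2** ([Hi, AD, KT]). $\displaystyle\limsup_{g\to\infty} g\log\delta_g\le\log\tfrac{3+\sqrt5}{2}\approx0.9624$.

The golden ratio conjecture asserts that this number is the limit. On the other side, Penner's argument gives $\frac1{12}\log2\approx0.0578$. The best lower bound we know of comes from work of Hironaka–Tsang and Tsang.

**Theorem 1.3** ([HT, Ts]). With finitely many exceptions, a pseudo-Anosov all of whose singularities are punctures has $\mathrm{Ent}\ge2\log\frac{3+\sqrt5}{2}$.

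Puncturing a surface of genus $g$ at the singularities can raise $|\chi|$ to $6g-6$. So Theorem 1.3 gives $\liminf g\log\delta_g\ge\frac13\log\frac{3+\sqrt5}{2}\approx0.3208$. Theorem 1.3 is sharp, and the factor $3$ is the price of the punctures.

We give an argument in which the number of singularities plays no role. Let $v_8\approx3.66386$ be the volume of the regular ideal octahedron.

**Theorem 1.4.** $\displaystyle\liminf_{g\to\infty}g\log\delta_g\ge\frac{v_8}{2\pi}\approx0.5831$.

Thus the ratio of the upper to the lower bound in Question 1.1 drops from $3$ to about $1.65$. Theorem 1.4 is a consequence of the following result, whose first part holds in every genus.

**Theorem 1.5.**

1. If $\phi$ is a pseudo-Anosov on a closed surface and $b_1(\mathbb T(\phi))\ge2$, then $\mathrm{Ent}(\phi)\ge v_8/\pi$.
2. For each $\epsilon>0$, only finitely many conjugacy classes of pseudo-Anosovs on closed surfaces, over all genera, have $\mathrm{Ent}<v_8/\pi-\epsilon$.

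We do not settle Question 1.1. The golden ratio conjecture remains open.

Our starting point is a comparison of entropy with volume. Kojima and McShane [KM] proved $\mathrm{vol}(\mathbb T(\phi))\le3\pi\,\mathrm{Ent}(\phi)$. Rudd [Ru] recently improved the constant for closed surfaces, by constructing metrics of scalar curvature $-6$ and applying Perelman's theorem. We need the constant $\pi$, and we need punctured surfaces. We include a proof by this method (Proposition 2.3) and claim no novelty for it.

When $b_1=1$, this inequality combines with Agol's volume bound for two cusps [Ag] and a limit argument of Aaber and Dunfield [AD]. The difficulty lies with closed manifolds having $b_1\ge2$. Aaber and Dunfield conjectured that these have volume at least $v_8$, which would imply Theorem 1.5(1). We get around their conjecture as follows.

If the volume is less than $v_8$, a surface in the boundary of the fibered cone cuts the manifold into a book of $I$-bundles. The bindings yield closed orbits of the suspension flow, and these are short because they appear on an edge of the Newton polygon of the Alexander polynomial. We drill them out. Either the drilled manifold has too much volume, or its guts are as simple as possible. In the second case the Alexander polynomial is not divisible by any factor of its edge polynomial, and an integrality argument bounds the entropy from below.

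Section 2 recalls the facts we use. Section 3 proves two estimates, one for polynomials and one for volumes. Section 4 studies closed bundles of small volume, and Section 5 proves the theorems.

## 2. Notation and basic facts

Except in Sections 2.3, 2.4, 3.2 and 5, $\phi$ is a pseudo-Anosov on a closed surface, $M=\mathbb T(\phi)$ has $b_1\ge2$, and $h=\log\lambda(\phi)$.

### 2.1. Thurston norm

Let $u\in H^1(M;\mathbb Z)$ be dual to the fiber, so that $\mathrm{Ent}(\phi)=h\|u\|$ for the Thurston norm. The class $u$ is interior to the cone $C$ over a top dimensional face. Integral classes in the interior of $C$ are fibered, and those in $\partial C$ are not [T1]. By Fried [F1], all fibered classes in $C$ have the same pseudo-Anosov suspension flow, up to isotopy and reparametrization. Every class in $C$ is nonnegative on its closed orbits.

Fix a primitive sublattice $H^*\subset H^1(M;\mathbb Z)$ of rank two containing $u$. Its dual $H\cong\mathbb Z^2$ is a quotient of $H_1(M)$. We write $H$ multiplicatively, and use the same letter for a loop and its class in $H$. The cone $C$ meets $H^*\otimes\mathbb R$ in a sector spanned by two primitive classes $\xi_1,\xi_2\in\partial C$.

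### 2.2. Alexander polynomial

Let $\Delta\in\mathbb Z[H]$ be the image of the Alexander polynomial of $M$. It can be normalized to have the following properties; see [Tu] for the first two and [F2, Ji] for the third.

- **(A1)** For some $e\in H$, the involution $x\mapsto x^{-1}$ sends $\Delta$ to $\pm e^{-1}\Delta$.
- **(A2)** Let $\rho$ be a nontrivial homomorphism from $H$ to the multiplicative group of a field. Then $H_*(M;\rho)=0$ if and only if $\rho(\Delta)\ne0$. In that case $\rho(\Delta)$ is the Reidemeister torsion.
- **(A3)** Let $f$ be the return map of any flow transverse to a fibration whose class lies in the open sector. Then
$$\Delta=\exp\sum_{k\ge1}\frac1k\sum_{\mathcal F}\mathrm{ind}(\mathcal F)\,[\mathcal F].$$
Here $\mathcal F$ runs over the fixed point classes of $f^k$, and $[\mathcal F]\in H$ is the class of the corresponding closed orbits.

The *edge polynomial* $A_i$ is the sum of the terms of $\Delta$ on which $\xi_i$ vanishes. Let $\deg A_i$ be the largest value of $u$ on these terms.

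**Lemma 2.1.**

1. The terms of $\Delta$ satisfy $0\le\xi_i\le\xi_i(e)=\|\xi_i\|$. The coefficients of $1$ and $e$ are $1$ and $\pm1$, and $u(e)=\|u\|$.
2. If $\rho:H\to\mathbb C^*$ satisfies $\log|\rho|=-(\sigma u+r\xi_i)$ with $\sigma>h$ and $r\ge0$, then $\rho(\Delta)\ne0$.
3. $\deg A_1+\deg A_2\le\|u\|$.

*Proof.* Apply (A3) to the pseudo-Anosov flow.

(1) The constant term is $1$, and every other term is a product of classes of closed orbits. So $\xi_i\ge0$ on all terms, and (A1) gives the upper bounds and the coefficient of $e$. For a primitive $v$ in the open sector, the substitution $x\mapsto t^{v(x)}$ turns $\Delta$ into the characteristic polynomial of the monodromy on homology, divided by $(1-t)^2$. This has degree $\|v\|$. Hence $v(e)=\|v\|$ on the whole sector.

(2) The $k$th iterate of the monodromy has $O(e^{kh})$ fixed points, with bounded indices. So the series in (A3) converges absolutely at $\rho$.

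(3) Write $u=\alpha\xi_1+\beta\xi_2$ with $\alpha,\beta>0$. By (1), $\deg A_1\le\beta\xi_2(e)$ and $\deg A_2\le\alpha\xi_1(e)$. These bounds add up to $u(e)$. $\Box$

### 2.3. Guts

Let $P$ be an essential surface in an orientable hyperbolic $3$-manifold $N$ of finite volume. Cut $N$ along $P$. The *guts* are the acylindrical pared pieces of the result, that is, those which carry a hyperbolic metric with totally geodesic boundary. We measure their volume in this metric.

**Theorem 2.2** ([AST, Corollary 2.2 and Theorem 9.1], [Mi]). $\mathrm{vol}(N)\ge\mathrm{vol}(\text{guts})\ge v_8\,|\chi(\text{guts})|$.

Suppose that $N$ is closed and the guts are empty. Then the cut manifold is a *book of $I$-bundles* [CS]. It is a union of $I$-bundles over surfaces of negative Euler characteristic (the *pages*) and solid tori (the *bindings*). Each vertical boundary annulus of a page is attached to a binding along a homotopically nontrivial annulus.

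### 2.4. Entropy and volume

**Proposition 2.3** (cf. [Ru]). Every pseudo-Anosov $\phi$ on a surface of finite type satisfies $\mathrm{vol}(\mathbb T(\phi))\le\pi\,\mathrm{Ent}(\phi)$.

*Proof.* Suppose first that $\varSigma$ is closed, and put $h=\log\lambda(\phi)$. Represent the unit speed Teichmüller axis of $\phi$ by hyperbolic metrics $g_t$ with $\partial_tg_t$ trace-free and divergence-free. Such a family is determined by $g_0$. So $g_{t+h}$ is the pullback of $g_t$ by a fixed diffeomorphism representing $\phi^{\pm1}$.

We have $|\partial_tg_t|^2=8|\mu_t|^2$, where $\mu_t$ is the harmonic Beltrami differential of the velocity. The harmonic representative minimizes the $L^2$ norm, and the Teichmüller representative has modulus $1$. Hence $\int|\mu_t|^2\,dA\le2\pi|\chi(\varSigma)|$.

For $\epsilon>0$, define a smooth positive function $\Lambda$ by solving
$$(1-\nabla^2)(\Lambda^2)=|\mu_t|^2+\epsilon$$
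on each fiber, where $\nabla^2$ is the Laplacian of $g_t$. The metric $\frac12g_t+\Lambda^2dt^2$ descends to $\mathbb T(\phi)$. Its fibers are minimal, with scalar curvature $-4$ and second fundamental form of square norm $2|\mu_t|^2/\Lambda^2$. Its scalar curvature is therefore
$$-4-\frac{2|\mu_t|^2}{\Lambda^2}-\frac{4\nabla^2\Lambda}{\Lambda}=-6+\frac{2\epsilon+4|\nabla\Lambda|^2}{\Lambda^2}\ \ge\ -6 .$$
By Perelman's theorem [AST, Theorem 3.1], its volume is at least the hyperbolic volume. Since $\int\Lambda^2dA=\int(|\mu_t|^2+\epsilon)\,dA$, the Cauchy–Schwarz inequality gives
$$\mathrm{vol}(\mathbb T(\phi))\le\frac12\int_0^h\!\!\int\Lambda\,dA\,dt\le\pi|\chi(\varSigma)|\,h\sqrt{1+\epsilon}.$$
Let $\epsilon\to0$.

If $\varSigma$ has punctures, replace them by cone points of large order $n$. The mapping torus becomes a hyperbolic orbifold $O_n$, and $\mathrm{vol}(O_n)\to\mathrm{vol}(\mathbb T(\phi))$ as $n\to\infty$ [T2]. The orbifold fiber is covered by a closed surface, say with degree $d$, whose Euler characteristic is at most $d|\chi(\varSigma)|$ in absolute value. Some power $\phi^k$ lifts to a pseudo-Anosov with dilatation $\lambda(\phi)^k$. The mapping torus of the lift covers $O_n$ with degree $kd$. The closed case gives $\mathrm{vol}(O_n)\le\pi\,\mathrm{Ent}(\phi)$. $\Box$

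## 3. Two estimates

### 3.1. Zeros of the Alexander polynomial

Fix $\xi\in\{\xi_1,\xi_2\}$, with edge polynomial $A$. Choose a basis $z,y$ of $H$ with $\xi(z)=0$, $u(z)>0$ and $\xi(y)=1$. Then $\Delta(z,y)$ is a polynomial in $y$ with constant term $A(z)$.

**Lemma 3.1.** Suppose that $A=1+K+\dots+K^{w-1}$, where $w\ge2$ and $K$ is a positive power of $z$. Suppose also that $\deg A\le\|u\|/2$, and that $\Delta(\zeta,y)$ is not the zero polynomial for any root $\zeta$ of $A$. Then $h\|u\|>v_8/\pi$.

*Proof.* Fix $\sigma>h$, and put $c=\sigma\|u\|/2$ and $x=\sigma u(K)$. Thus $(w-1)x\le c$. For a root $\zeta$ of $A$ and $|\eta|=1$, consider the entire function
$$E(s)=e^{s\|u\|/2}\,\Delta\big(\zeta e^{-su(z)},\ \eta e^{-su(y)}\big).$$
It is bounded on the strip $|\mathrm{Re}\,s|\le\sigma$. By (A1) it satisfies $|E(-\bar s)|=|E(s)|$. Since $\log|E|$ is subharmonic, the Poisson formula for the strip gives
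$$\log|\Delta(\zeta,\eta)|\le\int_{\mathbb R}\log|E(\sigma+it)|\,\kappa(t)\,dt,\qquad\kappa(t)=\frac1{2\sigma}\,\mathrm{sech}\frac{\pi t}{2\sigma}.$$

We average over $\eta$. The left side becomes the logarithmic Mahler measure $m(\Delta(\zeta,\cdot))$. On the right side we use Lemma 2.1(2): if $|z|=e^{-\sigma u(z)}$, the polynomial $\Delta(z,\cdot)$ has no zero in $0<|y|\le e^{-\sigma u(y)}$. Its value at $y=0$ is $A(z)\ne0$. Jensen's formula gives
$$m(\Delta(\zeta,\cdot))\le c+\int_{\mathbb R}\log\big|A(\zeta e^{-(\sigma+it)u(z)})\big|\,\kappa(t)\,dt. \tag{3.1}$$

Define
$$\varpi(x)=e^{-x}\,\mathrm{sech}\,x=\frac{2}{e^{2x}+1},\qquad S(x)=\sum_{k\ge1}\frac{\varpi(kx)}k .$$
Let $\omega$ be the value of $K$ at $z=\zeta$, a $w$th root of unity other than $1$. Expand the logarithm of $A=(1-K^w)/(1-K)$ and use $\int e^{irt}\kappa(t)\,dt=\mathrm{sech}(\sigma r)$. The integral in (3.1) becomes
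$$-S(wx)+\sum_{k\ge1}\frac{\mathrm{Re}(\omega^k)\,\varpi(kx)}{k}.$$

Now average (3.1) over the roots $\zeta$ of $A$. The product $\prod_\zeta\Delta(\zeta,y)$ is a nonzero polynomial with integer coefficients, so the left side has nonnegative average. Each $\omega\ne1$ occurs equally often, so the last sum has average $(S(wx)-S(x))/(w-1)$. We obtain
$$c\ \ge\ \frac{S(x)+(w-2)S(wx)}{w-1}\ \ge\ S((w-1)x)\ \ge\ S(c),$$
because $S$ is convex and decreasing on $(0,\infty)$.

The first four terms of the series give $S(0.584)>0.474+0.088+0.019+0.004>0.584$. Hence $c>0.584$. Letting $\sigma\to h$, we get $h\|u\|\ge1.168$, whereas $v_8/\pi<1.167$. $\Box$

### 3.2. Guts over a one-holed torus

Let $G$ be a one-holed torus, and let $a,b\subset G$ be essential simple closed curves with intersection number $q\ge1$. Let $X(a,b)$ be $G\times[0,1]$, pared along $a\times1$, $b\times0$ and $\partial G\times[0,1]$. It carries a hyperbolic metric whose geodesic boundary consists of two thrice-punctured spheres.

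**Lemma 3.2.** If $q\ge3$, then $\mathrm{vol}(X(a,b))\ge\frac32v_8$.

*Proof.* Choose $\theta\in\mathrm{Mod}(G)=SL_2(\mathbb Z)$ with $\theta(a)=b$. Gluing the two thrice-punctured spheres by $\theta$ gives a hyperbolic manifold of the same volume. Let $\mathsf L=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ be a twist about $a=(1,0)$, and let $\mathsf R=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$. The mapping tori of $\mathsf L^i\theta\mathsf L^j$ are Dehn fillings of the glued manifold, so the hyperbolic ones have smaller volume.

After twisting about $a$ we have $b=(r,q)$ with $0<r<q$. A reflection replaces $r$ by $q-r$, and $q\ge3$, so we may assume $r\ne1$. We can then take $\theta$ to be a positive word $W$ that begins and ends with $\mathsf R$. The word contains $\mathsf L$, since $\mathsf R^q(a)=(1,q)$. It suffices to bound the volumes of the bundles with monodromy $\mathsf L^{2k}W$ as $k\to\infty$.

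We use Guéritaud's description [Gu, Sections 5–9]. There is one ideal tetrahedron between any two consecutive letters of the cyclic word. It is a *hinge* if the two letters differ. Attach a real parameter to each tetrahedron. If three consecutive parameters are $\alpha,\beta,\gamma$, give the middle tetrahedron the angles
$$(\alpha+\beta-\gamma,\ -\alpha+\beta+\gamma,\ \pi-2\beta)\quad\text{if it is a hinge,}$$
$$(\alpha+\gamma,\ 2\beta-\alpha-\gamma,\ \pi-2\beta)\quad\text{otherwise.}$$
The volume of the bundle is the maximum of the total volume of the tetrahedra, over all parameters for which the angles are nonnegative.

The block $\mathsf L^{2k}$ is adjacent to $2k+1$ tetrahedra, and the two outermost are hinges. Give the $j$th tetrahedron from the nearer end the parameter $\frac\pi2-\mathrm{arccot}\,j$, for $1\le j\le k+1$. Give all remaining tetrahedra the parameter $\frac\pi4$. All angles are then nonnegative, and for $j\le k$ the $j$th tetrahedron has shape $(j+i)^2$.

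Let $D$ be the Bloch–Wigner function, so that $D(i)=D(1+i)=v_8/4$. The identity $D(\tau^2)=2D(\tau)-2D(\tau+1)$ shows that these $2k$ tetrahedra have total volume $4D(1+i)-4D(k+1+i)$. This tends to $v_8$.

Since $W$ contains $\mathsf L$, there are at least two more hinges. They have angles $(\frac\pi4,\frac\pi4,\frac\pi2)$, and together they contribute at least $v_8/2$. $\Box$

## 4. Closed bundles of small volume

In this section we assume that $\mathrm{vol}(M)<v_8$. We fix $\xi\in\{\xi_1,\xi_2\}$ and keep the notation $A,z,y$ of Section 3.1.

### 4.1. A book of $I$-bundles

Let $R$ be an oriented incompressible surface dual to $\xi$, with $-\chi(R)=\|\xi\|$ and without sphere or torus components. Cutting $M$ along $R$ gives a manifold $Q$ with boundary $R_-\sqcup R_+$. By Theorem 2.2, $Q$ is a book of $I$-bundles.

Every page is a product joining $R_-$ to $R_+$. Indeed, suppose that the whole horizontal boundary of a page lies in $R_+$, say. Replacing it by the vertical boundary of that page gives a homologous surface of smaller complexity, which is impossible.

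Consequently, the boundary of a binding $V$ meets $R_-$ in $n$ annuli and $R_+$ in $n$ annuli, and these alternate. They wind $w\ge1$ times around $V$. If $n=w=1$, then $V$ is a product and we absorb it into the pages. So we may assume $nw\ge2$ for every binding. At least one binding remains, because $\xi$ is not fibered.

**Lemma 4.1.** The class $u$ does not vanish on the core of any binding.

*Proof.* Let $\mathbb F$ be $\mathbb Q$ or a finite prime field. We use coefficients in $\mathbb K=\mathbb F(z)$ on $R$ and $Q$, and in $\mathbb K(y)$ on $M$.

The class $u$ is nonzero on each component of $R$. Otherwise that component would be isotopic to the fiber, the other components would be too, and $\xi$ would be a multiple of $u$. Hence $H_*(R;\mathbb K)$ is concentrated in degree $1$, where it has dimension $\|\xi\|$.

By Lemma 2.1(1), the image of $\Delta$ in $\mathbb K[y]$ has degree $\|\xi\|$ and nonzero constant term. So $M$ is acyclic over $\mathbb K(y)$, by (A2). The Mayer–Vietoris sequence now shows that $H_*(Q;\mathbb K)$ is also concentrated in degree $1$, with dimension $\|\xi\|$. It also shows that, up to a unit of $\mathbb K[y^{\pm1}]$,
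$$\Delta=\det(i_--y\,i_+),\qquad i_\pm:H_1(R_\pm;\mathbb K)\to H_1(Q;\mathbb K).$$
Comparing degrees, we see that $i_-$ is invertible. Thus $H_*(Q,R_-;\mathbb K)=0$. The pages are products, so excision gives $H_*(V,V\cap R_-;\mathbb K)=0$ for every binding $V$.

If $u$ vanished on the core of $V$, the coefficients on $V$ would be constant. But $H_1(V,V\cap R_-;\mathbb F)\ne0$ for $\mathbb F=\mathbb Q$ when $n\ge2$, and for $\mathbb F$ of characteristic dividing $w$ when $n=1$. $\Box$

### 4.2. Page structures

For a multicurve $c$ in a surface $F$, let $F_c$ be the complement of an open regular neighborhood of $c$. Suppose that the exterior of a nonempty link $L\subset M$ is presented as
$$N=F\times[0,1]\big/(x,1)\sim(\psi(x),0).$$
Here $F$ is a compact oriented surface, possibly disconnected, $a$ and $b$ are multicurves in its interior, and $\psi:F_a\to F_b$ is a homeomorphism. Let $P\subset N$ be the image of $F_a\times1$.

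The boundary of $N$ is a union of annuli of three kinds. The *top annuli* are neighborhoods of $a\times1$, the *bottom annuli* are neighborhoods of $b\times0$, and the *side annuli* form $\partial F\times[0,1]$. On the torus around a component $K$ of $L$, top and bottom annuli alternate if side annuli are ignored. Let $n(K)$ be the number of top annuli on this torus, and let $w(K)$ be the number of times that each winds along $K$.

We call such a presentation a *page structure* if it satisfies the following conditions.

- **(P1)** The surface $P$ is dual to $\xi|_N$ and $-\chi(P)=\|\xi\|$. Each component of $P$ has negative Euler characteristic and is $\pi_1$-injective in $M$.
- **(P2)** Each component $K$ of $L$ has $n(K)w(K)\ge2$, and is oriented so that $u(K)>0$.

Section 4.1 provides a page structure, with $F=R$ and with $L$ the union of the cores of the bindings. In any page structure $\xi(K)=0$ for all $K\subset L$, because a power of $K$ is homotopic into $P$.

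Choose a page structure for which $L$ has the fewest components. Among these, choose one for which $F$ has the most boundary components; this number is bounded by (P1). Put $a$ and $b$ in minimal position. The first case in the next proof is a form of Agol's annulus compression [Ag].

**Lemma 4.2.** Every component of $b$ meets $a$, and every component of $a$ meets $b$.

*Proof.* By symmetry it suffices to rule out a component $\beta$ of $b$ disjoint from $a$.

Suppose that $\beta$ is not parallel to a component of $a$. By (P1) it is not parallel to $\partial F$, so it is essential and nonperipheral in $F_a$. The annulus $\beta\times[0,1]$ has just one end on $\partial N$. Removing a neighborhood of it changes $N$ only by an isotopy. The result is a page structure with
$$F'=F_\beta,\qquad a'=a,\qquad b'=(b\setminus\beta)\cup\psi(\beta).$$
The link and the numbers $n(K),w(K)$ are unchanged, while $F'$ has more boundary components than $F$. This is a contradiction.

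Suppose next that $\beta$ is parallel to a component of $a$, and isotope it onto that component. Now $\beta\times[0,1]$ joins a bottom annulus to a top annulus. Removing a neighborhood of it gives a manifold $N'$ presented by
$$F'=F_\beta,\qquad a'=a\setminus\beta,\qquad b'=b\setminus\beta,$$
with the same $\psi$ and the same $P$.

Each torus of $\partial N'$ contains a curve which is essential in $M$. As $M$ is irreducible and atoroidal, the torus bounds a solid torus. By (P1) this solid torus contains no component of $P$, so it contains no component of $N'$. Hence $M\setminus\mathrm{int}\,N'$ is a union of solid tori.

Attaching both ends of our annulus to one solid torus would produce a noncyclic fundamental group. So the annulus joins two different solid tori, with cores $K_1$ and $K_2$, and their union is a solid torus with some core $K'$. We have $n(K')=n(K_1)+n(K_2)-1$. Each $K_i$ is homotopic to a nonzero power of $K'$, so $w(K')\ge w(K_i)$ and $u(K')\ne0$. We have found a page structure whose link has fewer components, again a contradiction. $\Box$

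### 4.3. The link consists of closed orbits

**Lemma 4.3.** Every incompressible torus in $N$ is boundary parallel.

*Proof.* The manifold $N$ is irreducible, since $M$ is irreducible and no component of $L$ lies in a ball. Isotope an incompressible torus to meet $P$ minimally. It is cut into incompressible annuli in $F\times[0,1]$. Each piece is either vertical, over a curve that can be isotoped off $a$ and off $b$, or parallel to a top or bottom annulus.

Suppose that all pieces are vertical. Then the torus contains a loop with $\xi\ne0$. It also contains a curve of $P$, which is nontrivial in $\pi_1(M)$ and has $\xi=0$. These generate a subgroup $\mathbb Z^2\subset\pi_1(M)$, which is impossible.

So some piece has an end parallel to $\partial P$. By Lemma 4.2, a vertical piece cannot lie over a curve parallel to a component of $a$ or $b$. Hence any piece with an end parallel to $\partial P$ is parallel to a top, bottom or side annulus, and its other end is parallel to $\partial P$ as well. Going around the torus, we find that it is boundary parallel. $\Box$

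**Proposition 4.4.**

1. The edge polynomial is $\displaystyle A=\prod_{K\subset L}\frac{(1-K^{w(K)})^{n(K)}}{1-K}$.
2. The manifold $N$ is hyperbolic, and $L$ is isotopic to a union of closed orbits of the suspension flow of $\phi$.

*Proof.* We construct an auxiliary flow $\Psi$ on $M$. On $F\times[0,1]$ it is the upward flow. On the solid torus around $K$, it is the standard local model of a pseudo-Anosov closed orbit with $p(K)=n(K)w(K)$ prongs, each of which closes up after $w(K)$ turns. Orbits enter this solid torus through the top annuli, leave through the bottom annuli, and are tangent to the annuli in between. (We thicken $P$ so that such an annulus always separates a top annulus from a bottom one.)

The infinite cyclic cover of $N$ defined by $\xi$ is a union of copies of $F\times[0,1]$, indexed by their *level* in $\mathbb Z$. An orbit entering a solid torus through a top annulus either converges to the core or leaves through one of the two neighboring bottom annuli. These bottom annuli lie at a higher level. Thus the level rises by at least one between consecutive passages through $F\times[0,1]$. This has two consequences.

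First, $\xi$ is positive on every closed orbit of $\Psi$ outside $L$.

Second, the asymptotic cycle of any invariant probability measure $\nu$ satisfies $\xi(\nu)\ge\nu(F\times[0,1])$. By (P2), we can represent $u$ by a closed $1$-form which is positive along $\Psi$ on the solid tori. So for large $j$, the class $u+j\xi$ is positive on all asymptotic cycles. By Schwartzman's theorem [Sc], $\Psi$ has a cross section dual to the primitive class $v$ on the ray of $u+j\xi$. This class lies in the open sector. Let $f$ be the return map.

(1) Apply (A3) to $\Psi$. Only the orbits in $L$ contribute to terms with $\xi=0$. The $k$th iterate of $K$ has index $1-p(K)$ if $w(K)$ divides $k$, and index $1$ otherwise. These indices give the stated product.

(2) Blow up the points of $L$ in the cross section to boundary circles. The mapping torus of the blown-up map $f$ is $N$. This map is not isotopic to a periodic map, since $M$ is hyperbolic, and it is irreducible by Lemma 4.3. So it is isotopic to a pseudo-Anosov map $f'$, and $N$ is hyperbolic. Let $p'(K)$ be the number of prongs of $f'$ at the circles belonging to $K$. We claim that $p'(K)=p(K)$.

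Choose $k$ so that $f^k$ and $f'^k$ fix all boundary circles and all prongs at them. Consider the fixed points whose closed orbits are freely homotopic in $N$ into the boundary torus $T_K$ around $K$. The sum of their indices is an isotopy invariant [Ji].

For both maps, these fixed points are exactly those on $T_K$. Indeed, distinct boundary tori of the hyperbolic manifold $N$ contain no freely homotopic essential curves. Interior orbits of $f$ have $\xi>0$, while $\xi$ vanishes on $T_K$. Interior orbits of a pseudo-Anosov map are never peripheral [JG].

A boundary circle with $p$ fixed prongs contributes $-p$ to the sum. Therefore $-v(K)p(K)=-v(K)p'(K)$, which proves the claim.

By (P2), $f'$ has at least two prongs at each boundary circle. Collapsing the circles therefore gives a pseudo-Anosov map of the closed surface, isotopic to the monodromy of $v$. By uniqueness of pseudo-Anosov representatives, $L$ is isotopic to a union of closed orbits of the suspension flow for $v$. By Section 2.1, this is also the suspension flow of $\phi$. $\Box$

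### 4.4. The guts of the drilled manifold

Let $G\subset F$ be the subsurface filled by $a\cup b$. By Lemma 4.2, each component of $G$ contains intersecting curves of $a$ and $b$. The guts of $N$ cut along $P$ are $G\times[0,1]$, pared along $a\times1$, $b\times0$ and $\partial G\times[0,1]$.

If $\chi(G)=-1$, then $G$ is a one-holed torus. In this case $a$ and $b$ are connected, because by (P1) neither has parallel components. Hence $L$ is a knot $K$ with $n(K)=1$ and $w=w(K)\ge2$. Proposition 4.4(1) then reads
$$A=1+K+\dots+K^{w-1}.$$

**Lemma 4.5.** Suppose that $G$ is a one-holed torus and that $a$ and $b$ intersect once or twice. Then $\Delta(\zeta,y)$ is not the zero polynomial for any root $\zeta$ of $A$.

*Proof.* Define $\rho:H\to\mathbb C(y)^*$ by $z\mapsto\zeta$ and $y\mapsto y$. Then $\rho(K)\ne1$ and $\rho(K^w)=1$. By (A2), it suffices to prove $H_*(M;\rho)=0$. The solid torus around $K$ and its boundary are acyclic, so we may replace $M$ by $N$. We have $H_0(N;\rho)=H_3(N;\rho)=0$ and $\chi(N)=0$. So it is enough to prove $H_1(N;\rho)=0$.

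We first check that $\rho$ is trivial on $G$. Orient $a$ and $b$ so that both represent $K^w$ in $H$. If they intersect once, they generate $H_1(G)$. If they intersect twice, then $a-b=2c$ in $H_1(G)$ for some $c$, and $b,c$ form a basis. The class $c$ is trivial in the torsion-free group $H$. In both cases $\rho$ is trivial on $H_1(G)$.

On the infinite cyclic cover of $N$ defined by $\xi$, the character $z\mapsto\zeta$ defines a local system with fiber $\mathbb C$. All homology groups below have these coefficients. Let $Y$ be the union of the copies of $F\times[0,1]$ of level at most $0$, and let $\tau$ be the deck transformation that lowers the level by one. Then $\mathcal H=H_1(Y)$ is a finitely generated $\mathbb C[\tau]$-module, and
$$H_1(N;\rho)=\mathcal H\otimes_{\mathbb C[\tau]}\mathbb C(\tau).$$

The exact sequence of the pair $(Y,\tau Y)$ embeds $\mathcal H/\tau\mathcal H$ in
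$$H_1(Y,\tau Y)\cong H_1(F,F_b)\cong\mathbb C,$$
where the last isomorphism is intersection with $b$. The curve $a\times1$ at level $0$ defines a class $[a]\in\mathcal H$. The coefficients are trivial on $G$, so the image of $[a]$ in $\mathbb C$ is, up to a unit, the algebraic intersection number of $a$ and $b$. This is nonzero in a one-holed torus. Hence $[a]$ spans $\mathcal H/\tau\mathcal H$.

On the other hand, $a\times1$ lies on a lift of $\partial N$. This lift is a compact torus because $\xi$ vanishes on $\partial N$, and it is acyclic because $\rho(K)\ne1$. Its image under $\tau^k$ lies in $Y$ for large $k$. So $\tau^k[a]=0$.

The quotient of $\mathcal H$ by its torsion submodule is therefore a finitely generated free module which vanishes modulo $\tau$. It must be zero, and so $H_1(N;\rho)=0$. $\Box$

## 5. Proofs of the theorems

*Proof of Theorem 1.5(1).* Suppose that $\mathrm{Ent}(\phi)=h\|u\|<v_8/\pi$. By Proposition 2.3, $\mathrm{vol}(M)<v_8$, so Section 4 applies.

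By Lemma 2.1(3), we can choose $\xi\in\{\xi_1,\xi_2\}$ with $\deg A\le\|u\|/2$. Let $L$, $N$ and $G$ be as in Section 4. Proposition 4.4(1) and (P2) give
$$u(L)\le\sum_{K\subset L}\big(n(K)w(K)-1\big)\,u(K)=\deg A\le\tfrac12\|u\| .$$

By Proposition 4.4(2), $N$ is the mapping torus of the pseudo-Anosov obtained from $\phi$ by puncturing $u(L)$ periodic points. Puncturing does not change the dilatation. So Proposition 2.3 gives
$$\mathrm{vol}(N)\le\pi h\big(\|u\|+u(L)\big)\le\tfrac32\pi h\|u\|<\tfrac32v_8 .$$

Theorem 2.2 now forces $\chi(G)=-1$, so $G$ is a one-holed torus. By Theorem 2.2 and Lemma 3.2, the curves $a$ and $b$ intersect at most twice. Section 4.4 then verifies the remaining hypotheses of Lemma 3.1. That lemma gives $h\|u\|>v_8/\pi$, a contradiction. $\Box$

*Proof of Theorem 1.5(2).* We follow the limit argument of [AD]. Suppose that infinitely many conjugacy classes $\phi_j$ have $\mathrm{Ent}(\phi_j)<v_8/\pi-\epsilon$. A fixed surface has only finitely many conjugacy classes of bounded dilatation [Iv], so the genera tend to infinity.

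By part (1), each $M_j=\mathbb T(\phi_j)$ has $b_1=1$. Such a manifold determines the genus of its fiber, so infinitely many of the $M_j$ are distinct. By Proposition 2.3, their volumes are less than $v_8-\pi\epsilon$.

We apply the Jørgensen–Thurston theorem [T2] and pass to a subsequence. The $M_j$ are then Dehn fillings of one cusped hyperbolic manifold $N_\infty$, along slopes which are pairwise distinct on each cusp, and their volumes tend to $\mathrm{vol}(N_\infty)$. An orientable hyperbolic $3$-manifold with at least two cusps has volume at least $v_8$ [Ag]. Hence $N_\infty$ has one cusp.

The image of $H^1(N_\infty;\mathbb Q)$ in the cohomology of the cusp torus is a line, and its nonzero elements vanish on exactly one slope. For every other filling slope, $H^1(M_j;\mathbb Z)$ is the group of classes on $N_\infty$ which vanish on the cusp. A generator of this group is dual to a fixed closed surface in $N_\infty$. That surface bounds the Thurston norm of the fibered class of $M_j$ independently of $j$. This contradicts the growth of the genus. $\Box$

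*Proof of Theorem 1.4.* Let $\epsilon>0$. By Theorem 1.5(2), $(2g-2)\log\delta_g\ge v_8/\pi-\epsilon$ for all large $g$. $\Box$

**Remark 5.1.** The fillings of the Whitehead sister link exterior in [AD, KT] have volumes tending to $v_8$. So Proposition 2.3 and a lower bound for volume cannot by themselves give more than Theorem 1.4.

**Question 5.2.** Does every pseudo-Anosov on a closed surface with $b_1(\mathbb T(\phi))\ge2$ satisfy $\mathrm{Ent}(\phi)\ge2\log\frac{3+\sqrt5}{2}$?
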